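\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\Chat}{\widehat{\mathbb C}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Thurston's theorem for expanding branched coverings]
{Thurston's Theorem for Expanding Branched Coverings with Arbitrary Post-Critical Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an expanding branched covering of the two-sphere, other than a critically finite one with a parabolic orbifold, is topologically conjugate to a rational map if and only if Thurston's linear transformation, acting on all Jordan curves weighted by the square of their coarse length, has spectral radius less than one. The critical points may be recurrent, and their orbits may be dense.
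\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S^2$ is the unit sphere with its spherical metric and its usual complex structure, and $\Chat$ is a second copy on which rational maps act. Branched coverings are assumed to preserve orientation.

For a branched covering $f:S^2\to S^2$ of degree $d\ge 2$ with critical set $C_f$, put
$$
P_n=\bigcup_{i=1}^n f^i(C_f),\qquad P_f=\overline{\bigcup_{n\ge1}P_n}.
$$
Thus $P_n$ is the set of critical values of $f^n$. The map is \emph{critically finite} if $P_f$ is finite. It is \emph{sub-hyperbolic semi-rational} if the accumulation set $P_f'$ is finite and non-empty, $f$ is holomorphic near $P_f'$, and the cycles in $P_f'$ are attractive or super-attractive. In both cases, $f$ is \emph{equivalent} to a rational map $g$ if $\phi_0\circ f=g\circ\phi_1$, where $\phi_0,\phi_1:S^2\to\Chat$ are orientation-preserving homeomorphisms which are holomorphic on a neighborhood $V$ of $P_f'$ and isotopic rel $P_f\cup V$.

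Thurston's linear transformation sends a Jordan curve $\gamma$ to
\begin{equation}\label{op}
\sum_{\gamma'}\frac{1}{\deg\gamma'}\,\gamma',
\end{equation}
where $\gamma'$ runs over the components of the preimage of $\gamma$ and $\deg\gamma'$ is the degree with which $\gamma'$ covers $\gamma$. A \emph{Thurston obstruction} is a stable multi-curve in $S^2\setminus P_f$ on whose homotopy classes this transformation has spectral radius at least one.

\begin{known}[\cite{DH}]\label{A}
A critically finite branched covering with a hyperbolic orbifold is equivalent to a rational map exactly when it has no Thurston obstruction.
\end{known}

Cui and Jiang \cite{CJ} showed that this statement can fail as soon as $P_f$ is infinite, and introduced the semi-rational maps to repair it.

\begin{known}[\cite{CT,ZJ}]\label{B}
A sub-hyperbolic semi-rational branched covering is equivalent to a rational map exactly when it has no Thurston obstruction.
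\end{known}

Pilgrim in the first case, and Chen and Jiang in the second, identified the way in which an obstructed map degenerates.

\begin{known}[\cite{Pi,ChJ}]\label{C}
If a map as in Theorem~\ref{A} or~\ref{B} is not equivalent to a rational map, then the curves whose hyperbolic lengths tend to zero under Thurston's iteration form a Thurston obstruction.
\end{known}

The theory has been extended to parabolic cycles \cite{CT2} and to certain maps with rotation domains \cite{Zh,Wa}. In all these results each critical orbit is finite, converges to a cycle, or is eventually governed by a rotation. The proofs depend on this: a finite part of $P_f$ controls the rest, and only boundedly many curves can be short.

Milnor \cite{Mi} asked what remains of Thurston's method without critical finiteness. For polynomials, Kiwi \cite{Ki} characterized the possible topological models by means of external rays. For maps whose critical points are not recurrent and whose Julia set is the sphere, Ha\"{\i}ssinsky and Pilgrim \cite[Theorem 4.2.11]{HP} characterized rational maps by Cannon's conformality axioms, or by the quasisymmetric type of a visual metric; see also \cite{BM}. We know of no criterion in terms of (\ref{op}) which allows critical orbits to move chaotically in the Julia set. When $P_f=S^2$, there are not even any curves in $S^2\setminus P_f$.

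\vspace*{5pt}
\textbf{Question:} Does Thurston's linear transformation still decide which branched coverings are rational when nothing is assumed about $P_f$?

\vspace*{5pt}
We show that it does for all expanding maps. Attracting cycles are allowed, and near them we keep the holomorphy required in Theorem~\ref{B}.

\begin{definition}\label{exp}
A \emph{trap} for $f$ is a union $U$ of finitely many, possibly zero, Jordan domains with disjoint closures, such that $f$ is holomorphic near $\overline U$, $f(\overline U)\subset U$, and each cycle in $U$ is super-attractive or lies in $P_f'$. Put $\Omega=S^2\setminus U$. We call $f$ \emph{expanding}, with trap $U$, if no critical point in $\Omega$ is periodic and there is $\delta_0>0$ such that $\omega_n\to0$. Here $\omega_n$ is the supremum of $\diam K$ over all connected sets $K$ such that, for some $m\ge n$,
$$
f^m(K)\subset\Omega\quad\text{and}\quad\diam f^m(K)\le\delta_0 .
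$$
\end{definition}

For $U=\emptyset$ the condition $\omega_n\to0$ is the expansion axiom of \cite{BM,HP}; we do not assume that degrees of pull-backs are bounded. Every topological Collet--Eckmann rational map is expanding \cite{PRS}. In particular, the class contains all sub-hyperbolic and semi-hyperbolic rational maps, and a set of non-hyperbolic maps of positive measure in each degree \cite{As}.

The \emph{coarse length} $|\alpha|_\delta$ of a path or closed curve $\alpha$ is the largest number of non-overlapping subpaths of diameter at least $\delta$.

\begin{definition}\label{eig}
For $0<r,\delta\le\delta_0$, let $\Theta_n(r,\delta)\in[0,\infty]$ be the least constant such that
$$
\sum_{\gamma'\subset f^{-n}(\gamma)}\frac{|\gamma'|_r^2}{\deg\gamma'}\le\Theta_n(r,\delta)\,|\gamma|_\delta^2
$$
for all Jordan curves $\gamma\subset\Omega\setminus P_n$. The \emph{Thurston eigenvalue} of $f$ is
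$$
\lambda(f)=\lim_{n\to\infty}\Theta_n(r,\delta)^{1/n}.
$$
\end{definition}

The limit exists, does not depend on $r$ and $\delta$, and is a topological invariant of $(f,U)$ (Lemma~\ref{limit}). It is the spectral radius of (\ref{op}) when a curve $\gamma$ is given the norm $|\gamma|_\delta^2$.

\begin{theorem}[Main Theorem]\label{main}
Suppose $f$ is an expanding branched covering with trap $U$, and $f$ is not critically finite with a parabolic orbifold. Then either
\begin{itemize}
\item[(a)] $\lambda(f)<1$, and $f$ is conjugate to a rational map by a homeomorphism which is conformal on $U$; or
\item[(b)] $\lambda(f)\ge1$, and $f$ is not topologically conjugate to any rational map.
\end{itemize}
Moreover, {\rm(a)} holds if and only if $\Theta_n(\delta,\delta)<1$ for a single $n$ and a single $\delta\le\delta_0$.
\end{theorem}

The last assertion is a positive criterion involving one iterate, in the spirit of D.~Thurston's theorem for hyperbolic critically finite maps \cite{Th}. Sums of powers of lengths of lifts also appear as the $\ell^p$-contraction coefficients of self-similar groups \cite{MNZ}.

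The theorem has three limitations. The criterion involves infinitely many curves. The expansion hypothesis excludes indifferent cycles and infinitely renormalizable maps. Finally, we do not prove that the rational map is unique; when no critical point in the Julia set is recurrent, this follows from \cite[Theorem 9.1]{LM}.

Here is the idea of the proof. Instead of the lengths of short geodesics, we follow one number along Thurston's iteration: the modulus of the family of all paths of diameter at least $\delta$. Wide families of paths hardly cross, a principle familiar from \cite{KL}. So when this number is large, the images of the paths responsible for it behave like disjoint simple arcs, and $\lambda(f)<1$ forces it to decrease. The resulting bound does not depend on the size of $P_f$. We apply it to maps obtained by cutting off the critical orbits of $f$, which are realized by Theorems~\ref{A} and~\ref{B}, and pass to the limit. Conversely, for a rational map the length-area method gives $\lambda\le1$. The inequality is strict because most lifts of a curve are bent at a positive proportion of scales.

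The sections are arranged as follows. In \S2 we establish the basic properties of $\lambda(f)$. In \S3 we count large lifts of paths, and in \S4 we derive the upper bound for moduli. In \S5 we construct a semi-conjugacy from a rational map to $f$, and in \S6 we show that it is injective. In \S7 we bound $\lambda$ for rational maps. Theorem~\ref{main} is proved in \S8.

\section{The Thurston eigenvalue}

From now on $f$ satisfies the hypotheses of Theorem~\ref{main}. Note that $f^{-1}(\Omega)$ lies in the interior of $\Omega$. Put $J=\bigcap_nf^{-n}(\Omega)$. The letters $C$ and $c$ denote positive constants which may change from line to line.

We say that a path \emph{has $n$ $\delta$-pieces} if it can be cut into at most $n$ subpaths of diameter at most $\delta$. Cutting greedily shows that $\alpha$ has $|\alpha|_\delta+1$ $\delta$-pieces. Conversely, if $\alpha$ has $n$ $\delta$-pieces, then $|\alpha|_r\le n$ for every $r>\delta$.

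A \emph{pull-back of order $n$} of a connected set is a component of its preimage under $f^n$. For fixed $n$, pull-backs of small sets are uniformly small. Together with expansion, this shows that if $r$ is small enough, then all pull-backs of the disks $B(y,r)$, $y\in\Omega$, are as small as we please. Those of order $n\ge1$ lie in $\Omega$ and have diameter at most $\omega_{n-1}$.

Any two points of $\Omega$ are joined in $\Omega$ by a path with a bounded number of $\delta_0$-pieces. Lifting such paths gives
\begin{equation}\label{dense}
\sup_{x\in J}\dist(x,f^{-n}(a))\to0\qquad\text{for every }a\in\Omega.
\end{equation}

\begin{lemma}\label{shrink}
For $\delta\le\delta_0$ there are $C,\tau>0$ such that the following holds for all large $k$. If $f^k\circ\alpha$ is a path in $\Omega$ with $n$ $\delta$-pieces, then $|\alpha|_\delta\le Ce^{-\tau k}n$.
\end{lemma}

\begin{proof}
Choose $N$ with $\omega_N<\delta/2$. A path in $\Omega$ with $2^i$ $\delta$-pieces lifts under $f^N$ to paths with $2^{i-1}$ $\delta$-pieces. So for $i=\lfloor k/N\rfloor-1$, its lifts under $f^k$ have diameter less than $\delta$. Therefore each subpath of $\alpha$ of diameter at least $\delta$ contains at least $2^i-1$ of the $n$ lifted pieces.
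\end{proof}

\begin{lemma}\label{limit}
The limit $\lambda(f)$ exists, is independent of $r$ and $\delta$, and is invariant under topological conjugacies respecting the traps. For each $\delta\le\delta_0$ it equals $\inf_n\Theta_n(\delta,\delta)^{1/n}$.
\end{lemma}

\begin{proof}
Suppose $\omega_n<r$, and let $\gamma'$ be a component of $f^{-n}(\gamma)$. If $|\gamma|_\delta=0$, then $|\gamma'|_r=0$. Otherwise $|\gamma'|_r\le2|\gamma|_\delta\deg\gamma'$. Hence $\Theta_n(r,\delta)\le4d^n$. Since degrees multiply,
$$
\Theta_{m+n}(r,\delta)\le\Theta_m(r,s)\,\Theta_n(s,\delta)
$$
whenever the two factors are finite. Fekete's lemma gives the limit and the formula for $r=s=\delta$. The same inequality shows that changing $r$ and $\delta$ costs a bounded factor and a bounded shift of $n$. The invariance follows from this independence, because a conjugacy and its inverse are uniformly continuous.
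\end{proof}

\section{Counting lifts}

In \S\S3--6 we assume that $\lambda(f)<1$. Fix $\lambda_1\in(\lambda(f),1)$ and $\delta\le\delta_0/2$.

For a path $\alpha$ in $\operatorname{int}\Omega\setminus P_k$, let $N_k(\alpha,r)$ be the number of its $d^k$ lifts under $f^k$ which have diameter at least $r$. We call $\alpha$ \emph{$k$-thin} if it is an edge path in a finite embedded graph and $P_k$ meets at most two components of the complement of its trace. Subpaths of $k$-thin paths are $k$-thin.

\begin{proposition}\label{count}
Given $r>0$ and an integer $m\ge1$, there are $C$ and $k_0$ such that
$$
N_k(\alpha,r)\le C\lambda_1^kL^{2+1/m}
$$
whenever $k\ge k_0$ and $\alpha$ is a $k$-thin path with $L$ $\delta$-pieces.
\end{proposition}

\begin{proof}
We may assume $r\le\delta_0$.

\emph{Step 1.} Suppose first that $\alpha$ is a uniform limit of simple arcs. Take such an arc close to $\alpha$, and a Jordan curve $\gamma$ which runs closely along it and back and bounds a disk disjoint from $P_k$. Then $|\gamma|_{2\delta}\le2L$. The $d^k$ components of $f^{-k}(\gamma)$ have degree one and follow the $d^k$ lifts of $\alpha$. Hence
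$$
N_k(\alpha,r)\le4L^2\,\Theta_k(r/2,2\delta)\le C\lambda_1^kL^2 .
$$

\emph{Step 2.} Let $\alpha$ be $k$-thin. We show that at most $C\lambda_1^kL^2$ lifts of $\alpha$ have endpoints at distance at least $r$. This number depends only on the homotopy class of $\alpha$ in $S^2\setminus P_k$ rel endpoints.

Let $K$ be the trace of $\alpha$. Adding to $K$ the complementary components which miss $P_k$ gives a set which is contractible or is a deformation retract of a twice punctured sphere. So the homotopy class of a loop in $K$ is determined by a winding number, which we take to be zero in the first case. Erasing the loops of $\alpha$ in chronological order gives a simple arc $\alpha_1$, possibly a point, with the same endpoints and with $L$ $\delta$-pieces. Let $w$ be the winding number of $\alpha\alpha_1^{-1}$. If $w=0$, we apply Step~1 to $\alpha_1$.

Otherwise, let $\beta\subset K$ be a Jordan curve of winding number one with the least possible number $\ell$ of $\delta$-pieces. Loop erasure gives an arc $\alpha_2$ with $L$ $\delta$-pieces from the initial point of $\alpha$ to $\beta$, and
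$$
\alpha\simeq\alpha_2\,\beta^w\alpha_2^{-1}\alpha_1 .
$$
It suffices to bound $N_k(\cdot,r/4)$ for the four factors, and only $\beta^w$ needs an argument. If $\ell\le2$, its lifts have diameter at most $\omega_k<r/4$.

If $\ell\ge3$, we claim that every closed edge path in $K$ with $n$ $\delta$-pieces and winding number $v\ne0$ satisfies
$$
n-2\ge|v|(\ell-2).
$$
This is clear for Jordan curves. Otherwise split the path at a repeated vertex into two loops with fewer edges. They have $n_1$ and $n_2$ $\delta$-pieces, where $n_1,n_2\le n$ and $n_1+n_2\le n+2$. If one loop has winding number zero, apply induction to the other. If not, add the two inequalities. This proves the claim.

Taking $n=2L$ gives $|w|\ell\le6L$. Since $\beta^w$ is a uniform limit of simple spirals, Step~1 applies to it.

\emph{Step 3.} Put $b=\lceil L^{1/m}\rceil$ and parametrize $\alpha$ by $[0,b^m]$ so that the unit intervals are $\delta$-pieces. Let $\omega_k<r/4$. If a lift has diameter at least $r$, then at some integer time it is at distance at least $r/4$ from its initial point. Expanding this time in base $b$, we find an interval
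$$
[ub^{e+1},\,ub^{e+1}+vb^e],\qquad 0\le e<m,\quad1\le v\le b,
$$
over which the lift has endpoints at distance at least $r/4m$. For each $e$ there are $b^{m-e}$ such intervals, and each has $b^{e+1}$ $\delta$-pieces. By Step~2,
$$
N_k(\alpha,r)\le C\lambda_1^k\sum_{e<m}b^{m-e}b^{2e+2}\le Cm\lambda_1^kb^{2m+1}.
$$
Since $b\le2L^{1/m}$, this is the required bound.
\end{proof}

\section{Upper bound for moduli}

Fix an open set $U^+\supset\overline U$ such that $f$ is holomorphic near its closure and maps this closure into $U$. By a \emph{structure} we mean an orientation-preserving homeomorphism $\phi:S^2\to\Chat$ which is conformal on $U^+$. For $F=f^k$, the pull-back $F^*\phi$ is the structure, unique up to a M\"obius map, for which $\phi\circ F\circ(F^*\phi)^{-1}$ is rational. Let $M_r(\phi)$ be the conformal modulus of the $\phi$-image of the family of all paths of diameter at least $r$. It is finite because $\phi^{-1}$ is uniformly continuous.

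An arc \emph{crosses} a closed annulus if it joins the two boundary circles and otherwise lies in the interior. We write $|T|$ for the Lebesgue measure of $T\subset\mathbb R$. The next lemma says that if the images of a family of arcs rarely meet, then those which do meet run along each other.

\begin{lemma}\label{strip}
Let $F=f^k$, and let $A'\subset A$ be concentric closed round annuli with $\dist(A',\partial A)\ge r$. Let $(\beta_t)_{t\in T}$ be a Borel family of pairwise disjoint arcs crossing $A$, with $|T|<\infty$. Suppose that
$$
I(s)=\{t\in T\mid F(\beta_t)\cap F(\beta_s)\ne\emptyset\}
$$
has measure at most $2d^k$ for every $s\in T$. Then, after removing from $T$ a set whose measure is bounded in terms of $F$, $A$ and $r$ only, the paths $F\circ\beta_t$ avoid $P_k$ and have the following property. If $x\in\beta_t\cap A'$, $x'\in\beta_u\cap A'$ and $F(x)=F(x')$, then the lift of $F\circ\beta_u$ through $x$ or the lift of $F\circ\beta_t$ through $x'$ has diameter at least $r$.
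\end{lemma}

Here the first lift passes through $x$ at the time when $\beta_u$ passes through $x'$, and similarly for the second.

\begin{proof}
Put $\epsilon=r/6$ and let $Y_0$ be a finite $\epsilon$-dense subset of $S^2$. Choose a finite set $Y\supset F^{-1}(P_k\cup F(Y_0))$ which cuts $\partial A$ into arcs $e$ so short that all components of $F^{-1}(F(e))$ have diameter less than $\epsilon$. Remove the finitely many $t$ for which $\beta_t$ meets $Y$.

Two of the arcs divide $A$ into two closed strips. Call the arcs equivalent if one of these strips misses $Y$. This is an equivalence relation with at most $\sharp Y$ classes. The union of the strips belonging to one class is an increasing union of closed disks which $F$ maps into $S^2\setminus P_k$. So it carries exactly $d^k$ continuous maps $\sigma$ into $S^2$ with $F\circ\sigma=F$. Divide each class into a bounded number of subclasses such that, within a subclass and for each $\sigma$, the sets $\sigma(\beta_t)$ are $\epsilon$-close to each other in the Hausdorff metric.

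The arcs of a subclass are linearly ordered by their position. Remove the subclasses of measure at most $1$. In each of the others, choose two arcs $\beta_a$ and $\beta_b$ such that all but a set of measure at most $1$ of the subclass lies strictly between them. Remove that set, and remove $I(a)\cup I(b)$ from $T$. The total measure removed is bounded as stated.

Now let $t,u,x,x'$ be as in the statement. Let $S\supset\beta_t$ be the strip between the arcs $\beta_a$ and $\beta_b$ chosen for the subclass of $t$, and choose $\sigma$ with $\sigma(x)=x'$. Suppose the lift $\beta'$ of $F\circ\beta_u$ through $x$ has diameter less than $r$. Then it does not reach $\partial A$. It does not meet $\beta_a\cup\beta_b$, since $u\notin I(a)\cup I(b)$. So $\beta'\subset S$, and $\beta_u=\sigma(\beta')\subset\sigma(S)$.

The set $\sigma(S)$ misses $Y_0$, and $\sigma$ is open on the interior of $S$. Thus every point of $\sigma(S)$ is within $\epsilon$ of $\sigma(\partial S)$, hence within $2\epsilon$ of $\sigma(\beta_a\cup\beta_b)$, hence within $3\epsilon$ of $\sigma(\beta_t)$. Therefore
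$$
\diam\sigma(\beta_t)\ge\diam\beta_u-6\epsilon\ge r,
$$
and $\sigma\circ\beta_t$ is the lift of $F\circ\beta_t$ through $x'$.
\end{proof}

The following estimate is the heart of the paper.

\begin{proposition}\label{key}
For every $r>0$ there are $k$ and $C$ such that, with $F=f^k$,
$$
M_r(F^*\phi)\le\tfrac12M_\delta(\phi)+C
$$
for every structure $\phi$.
\end{proposition}

\begin{proof}
There is a finite family of round annuli, depending only on $r$, such that every path of diameter at least $r$ joins the boundary circles of one of them. Let $R$ be one of these annuli. In the structure $F^*\phi$ it is conformally a flat cylinder of height $1$ and some circumference $W$, and $W$ is the modulus of the family of paths joining its ends. Put $M=M_\delta(\phi)$ and $D=d^k$. It suffices to prove that
\begin{equation}\label{goal}
W\le\epsilon_kM+C_k,
\end{equation}
where $\epsilon_k\to0$ and neither $\epsilon_k$ nor $C_k$ depends on $\phi$.

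Let $\gamma_t$, $0\le t<W$, be the vertical segments of the cylinder. The family $\{\gamma_t\}_{t\in T}$ has modulus $|T|$. Fix $m$ with $\lambda_1d^{4/m}<1$, and write the spherical width of $R$ as $(2m+3)r_1$. For $0\le i\le m$ let $R_i$ be the middle subannulus of width $(2i+1)r_1$. Choose, measurably in $t$, subarcs $\gamma_t^0\subset\dots\subset\gamma_t^m$ of $\gamma_t$ such that $\gamma_t^i$ crosses $R_i$. We first discard three sets of parameters.

\emph{Segments whose images meet $\overline U$.} Such a segment contains a subpath in $F^{-1}(U^+)$ whose diameter is bounded below in terms of $k$. On that open set the complex structure given by $F^*\phi$ does not depend on $\phi$. So these parameters have measure at most $C_k$.

\emph{Segments whose images meet many others.} Let $I(s)$ be the set of $t$ with $F(\gamma^m_t)\cap F(\gamma^m_s)\ne\emptyset$. Let $\eta$ be the flat metric on $R$, extended by zero, and in conformal coordinates put
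$$
\eta_*(y)=\sum_{F(x)=y}\frac{\eta(x)}{|F'(x)|}.
$$
The set $I(s)$ lies in the horizontal projection of $R\cap F^{-1}(F(\gamma^m_s))$. So $|I(s)|$ is at most the $\eta_*$-length of $F\circ\gamma_s$. Integrating in $s$ and using the Cauchy--Schwarz inequality,
$$
\int_0^W|I(s)|\,ds\le\iint\eta_*^2\le D\iint\eta^2=DW.
$$
We discard those $s$ with $|I(s)|>2D$. They have measure at most $W/2$.

\emph{Segments whose images are not thin.} Apart from finitely many $t$, the path $F\circ\gamma_t^m$ avoids $P_k$. It is then a real-analytic immersion in the coordinate $\phi$, hence an edge path in a finite graph. If it is not $k$-thin, it separates three points of $P_k$ from each other. Two continua which both do this for the same three points must meet. So the remaining $t$ of this kind have measure at most $2D(\sharp P_k)^3$.

For the parameters which are left, put $L_i(t)=|F\circ\gamma^i_t|_\delta+1$. Let $k$ be so large that $\omega_k<r_1$; then $L_i(t)\ge2$. Choose a metric $\rho$, conformal for $\phi$ and of area at most $2M$, which gives length at least $1$ to every path of diameter at least $\delta$. Then $F\circ\gamma_t^i$ has $\rho$-length at least $L_i(t)/2$.

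Suppose that $L_i\ge L$ on a set $T$, and that $F$ is at most $N$-to-one on $E=\bigcup_{t\in T}\gamma_t^i$. Integrating $F^*\rho$ over $E$ in the flat coordinates gives $L|T|/2\le|T|^{1/2}(2NM)^{1/2}$, that is,
\begin{equation}\label{cs}
|T|\le8NM/L^2 .
\end{equation}
Taking $N=L=D$, we see that the set where $L_m\ge D$ has measure at most $8M/D$.

For every other $t$ there is $i<m$ with $L_{i+1}(t)\le D^{1/m}L_i(t)$. So these $t$ fall into at most $m(1+\log_2D)$ sets $T$, on each of which
$$
L\le L_i\le L_{i+1}\le2D^{1/m}L
$$
for a fixed $i$ and a fixed $L\le D$. Apply Lemma~\ref{strip} to such a set with $\beta_t=\gamma_t^{i+1}$, $A'=R_i$ and $A=R_{i+1}$, and discard the exceptional parameters. They have measure at most $C_k$.

Let $x_1,\dots,x_N$ be distinct points of $E$ with the same image, say $x_p\in\gamma^i_{t_p}$. Write $p\to q$ if the lift of $F\circ\beta_{t_p}$ through $x_q$ has diameter at least $r_1$. We have $p\to p$ for every $p$, and $p\to q$ or $q\to p$ for every pair. So for some $p$ we have $p\to q$ for at least $N/2$ values of $q$. By Proposition~\ref{count},
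$$
N\le2N_k(F\circ\beta_{t_p},r_1)\le C\lambda_1^kD^{4/m}L^2,
$$
with $C$ independent of $k$. Now (\ref{cs}) gives $|T|\le C\lambda_1^kD^{4/m}M$. Adding up,
$$
W\le\frac W2+C_k+\Big(\frac8D+Cm(1+\log_2D)\big(\lambda_1d^{4/m}\big)^k\Big)M,
$$
which proves (\ref{goal}).
\end{proof}

\section{Construction of a semi-conjugacy}

We first cut off the infinite critical orbits in $J$. It is important that this changes a given iterate of $f$ only by a homeomorphism.

\begin{lemma}\label{approx}
For large $j$ there are branched coverings $f_j=\chi_j\circ f$, where the homeomorphisms $\chi_j$ are the identity on $U^+$ and converge uniformly to the identity, with the following properties.
\begin{itemize}
\item[(1)] $U$ is a trap for $f_j$, $P_j\subset P_{f_j}$, and $f_j$ is either sub-hyperbolic semi-rational or critically finite with a hyperbolic orbifold.
\item[(2)] For $j\ge k$ we have $f_j^k=f^k\circ\psi_{j,k}$, where the homeomorphisms $\psi_{j,k}$ converge uniformly to the identity as $j\to\infty$.
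\item[(3)] The periodic points of $f_j$ in $P_{f_j}\cap\Omega$ lie in a finite set $\Pi\subset\Omega\setminus C_f$ which does not depend on $j$.
\end{itemize}
\end{lemma}

\begin{proof}
If $U\ne\emptyset$, let $a\in\partial U$. If $U=\emptyset$, take a fixed point $a_0$ of $f$, which exists by the Lefschetz formula and is not critical, and let $a\ne a_0$ be a preimage of it. In both cases $a$ is not periodic, so the sets $f^{-n}(a)$ are pairwise disjoint.

For large $j$, every point of the finite set $Z=J\cap(P_{j+1}\setminus P_j)$ has an infinite orbit. By (\ref{dense}), for large $n$ we can choose distinct points $w_z\in f^{-n}(a)$, $z\in Z$, as close to the points $z$ as we wish. Let $X$ be the union of $P_j$, the orbits of the critical values outside $J$, and the orbits of the points $f(w_z)$. The set $X\cap\Omega$ is finite. It contains no point of $Z$, and if $n$ is large it contains no $w_z$.

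Let $\chi_j$ send each $z$ to $w_z$ and be supported in disjoint Jordan disks of diameter less than $1/j$ which miss $X$ and the closure of $U^+$. Under $f_j$, each critical orbit is either unchanged, or follows the $f$-orbit until it would reach some $z\in Z$ and then follows the $f$-orbit of $w_z$. This gives (3), with $\Pi$ consisting of $a_0$, if defined, and the periodic points of $f$ in $\Omega\cap\bigcup_nP_n$. It also gives (1): if $Z=\emptyset$ then $f_j=f$, and otherwise $\sharp P_{f_j}\ge5$.

The map $\chi_j$ is isotopic to the identity rel $P_j$ by an isotopy whose tracks have diameter less than $1/j$. For $i\le j$, this isotopy lifts under $f^i$. We get homeomorphisms $\chi_{j,i}$ with $\chi_j\circ f^i=f^i\circ\chi_{j,i}$, which converge to the identity for fixed $i$. By induction, (2) holds with $\psi_{j,k}=\chi_{j,k}\circ\dots\circ\chi_{j,1}$.
\end{proof}

\begin{lemma}\label{unob}
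For large $j$, the map $f_j$ has no Thurston obstruction.
\end{lemma}

\begin{proof}
We may assume that $P_{f_j}$ contains three points which do not depend on $j$, since otherwise there are no non-peripheral curves. Fix a small $\epsilon>0$, depending only on $f$, $U$, $\Pi$ and these points. Choose $k$ with $\Theta_k(\epsilon/2,\epsilon)\le1/2$, and let $j$ be so large that $\chi_j$ and $\psi_{j,k}$ move points by less than $\epsilon/4$. Then
\begin{equation}\label{half}
\sum_{\gamma'\subset f_j^{-k}(\gamma)}\frac{|\gamma'|_\epsilon^2}{\deg\gamma'}\le\frac12|\gamma|_\epsilon^2
\end{equation}
for every Jordan curve $\gamma\subset\Omega\setminus P_{f_j}$.

An obstruction contains a multi-curve $\Gamma$ whose matrix $A$ is irreducible and has a positive eigenvector $v$ with eigenvalue at least $1$. Each curve of $\Gamma$ is homotopic to preimages of arbitrarily high order of curves of $\Gamma$. These preimages eventually lie in $\Omega$, because the cycles in $U$ belong to $P_{f_j}$. So we can choose in each class a representative $\gamma\subset\Omega$ minimizing $|\gamma|_\epsilon$. By (\ref{half}), the row vector $\ell=(|\gamma|_\epsilon^2)$ satisfies $\ell A^k\le\ell/2$. Pairing with $v$ gives $\ell=0$.

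Thus each representative bounds a disk of diameter less than $\epsilon$. This disk lies in $\Omega$; let $Z(\gamma)$ be the finite set of points of $P_{f_j}$ in it. It contains at most one critical value, so its pull-backs of order one are small disks. Two small disks with homotopic boundaries contain the same points of $P_{f_j}$, because they cannot cover the three chosen points. Hence $f_j(Z(\gamma'))\subset Z(\gamma)$ whenever $\gamma'$ is homotopic to a preimage of $\gamma$.

Take a cycle of curves in $\Gamma$ related in this way. Each of the corresponding sets $Z(\gamma)$ contains a periodic point, which lies in $\Pi$. Since $f$ is injective near each point of $\Pi$, the map $f_j$ is injective on $Z(\gamma)$. So all points of $Z(\gamma)$ are periodic, and $Z(\gamma)\subset\Pi$. As $\epsilon$ is small, $Z(\gamma)$ is a single point. Thus $\gamma$ is peripheral, a contradiction.
\end{proof}

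\begin{proposition}\label{semi}
There are a rational map $g$ of degree $d$ and a uniform limit of homeomorphisms $h:\Chat\to S^2$ such that $h\circ g=f\circ h$ and $h:h^{-1}(U)\to U$ is conformal.
\end{proposition}

\begin{proof}
Fix a large $j$. By Theorems~\ref{A} and~\ref{B}, there is an equivalence $\phi_0\circ f_j=g_j\circ\phi_1$ with $g_j$ rational.

We may assume that the set $V$, on which the isotopy is stationary and holomorphic, is a neighborhood of all cycles in $U$. Indeed, a cycle $(p_i)$ in $U$ outside $P'_{f_j}$ is super-attractive, and near it both maps have the form $z\mapsto z^{m_i}$ in B\"ottcher coordinates. Isotope $\phi_0$ to be the identity in these coordinates. Then $\phi_1$ is a rotation near $p_i$, and the isotopy can be chosen to consist of rotations there, with some total angle $t_i$. Turning $\phi_0$ through the angle $s_i$ near each $p_i$ changes $t_i$ to $t_i-s_i+s_{i+1}/m_i$. Since $\prod m_i>1$, all these angles can be made zero.

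Let $\xi^0$ be the corresponding isotopy of $S^2$ from the identity to $\phi_0^{-1}\phi_1$. Let $\xi^n$ be its lift under $f_j^n$ starting at the identity, and define $\phi_{n+1}$ by requiring that $\xi^n$ end at $\phi_n^{-1}\phi_{n+1}$. Then
$$
\phi_n\circ f_j=g_j\circ\phi_{n+1}.
$$
For large $n$, the map $\phi_n$ is a structure and $\xi^n$ is stationary on $U^+$. We claim that for every $\epsilon>0$ there is $C_\epsilon$ such that, for all large $j$ and then all large $n$,
\begin{equation}\label{bounds}
M_\epsilon(\phi_n)\le C_\epsilon\quad\text{and}\quad\sup_{z\in\Chat}\dist\big(\phi_n^{-1}(z),\phi_{n+1}^{-1}(z)\big)\le\epsilon .
\end{equation}

We have $\phi_{n+k}=((f^k)^*\phi_n)\circ\psi_{j,k}$. So Proposition~\ref{key} with $r=\epsilon/2$ gives $k$ and $C$, depending only on $\epsilon$, such that
$$
M_\epsilon(\phi_{n+k})\le\tfrac12M_\delta(\phi_n)+C
$$
for large $j$ and $n$. Taking $\epsilon=\delta$ and iterating, we get $\limsup_nM_\delta(\phi_n)\le2C$. The first bound in (\ref{bounds}) follows for every $\epsilon$.

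For the second, note that for large $n$ the non-constant tracks of $\xi^n$ lie in $\Omega$, and for a fixed $n$ they have a bounded number of $\delta$-pieces. Choose $N$ with $\omega_N<\min(\delta,\epsilon)/4$. By Lemma~\ref{approx}(2), for large $j$ a $\delta$-piece in $\Omega$ lifts under $f_j^N$ to paths of diameter less than $\min(\delta,\epsilon)/2$. So each $N$ steps halve the number of pieces, rounding up, and eventually all tracks have diameter less than $\epsilon$. This proves (\ref{bounds}).

Choose $n=n(j)$ by a diagonal argument, and put $H_j=\phi_n^{-1}$ and $H_j'=\phi_{n+1}^{-1}$. Then $H_j\circ g_j=f_j\circ H_j'$, the uniform distance between $H_j$ and $H_j'$ tends to zero, and $\limsup_jM_\epsilon(H_j^{-1})<\infty$ for each $\epsilon$. After a M\"obius change of coordinate, $H_j$ sends $0,1,\infty$ to three given points outside $U^+$.

The maps $H_j$ are equicontinuous. For suppose that a disk $B(z,\varrho)$ has image of diameter at least $\epsilon$. Each concentric circle of radius between $\varrho$ and a fixed $\varrho_0$ separates this disk from two of the points $0,1,\infty$. So its image has diameter at least some $\epsilon'>0$ depending only on $\epsilon$. The family of these circles has modulus at most $M_{\epsilon'}(H_j^{-1})$, which bounds $\varrho$ from below. Pass to a subsequence with $H_j\to h$ uniformly.

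Fix four points of $S^2$. By equicontinuity, their preimages under $H_j$ stay apart. If $B$ is a small disk and $j$ is large, then $H_j(g_j(B))=f_j(H'_j(B))$ is small, so $g_j(B)$ omits three of these preimages. By Montel's theorem, a subsequence of $g_j$ converges uniformly on $\Chat$. The limit $g$ is rational of degree $d$, and $h\circ g=f\circ h$.

Finally, the maps $H_j^{-1}|U^+$ are holomorphic and omit $0,1,\infty$. A limit $\phi$ of them satisfies $h\circ\phi=\mathrm{id}$ on $U^+$ and $\phi\circ h=\mathrm{id}$ on $h^{-1}(U^+)$.
\end{proof}

\section{Injectivity of the semi-conjugacy}

Let $g$ and $h$ be as in Proposition~\ref{semi}. Being a uniform limit of homeomorphisms, $h$ is onto, and preimages of connected sets under $h$ are connected. Hence, for a domain $B$, the $g$-pull-backs of $h^{-1}(B)$ are the sets $h^{-1}(W)$, where $W$ is an $f$-pull-back of $B$. The degrees on $W$ and on $h^{-1}(W)$ agree. For a disk $B$ disjoint from $P_n$ this holds because there are $d^n$ pull-backs of order $n$; in general, count preimages over such a disk inside $B$.

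\begin{lemma}\label{area}
For every small $r>0$ there is $C$ with the following property. If $y\in\Omega$, and $W'\subset W$ are pull-backs of order $n$ of $\overline{B(y,r)}$ and $B(y,2r)$, then
$$
\big(\diam h^{-1}(W')\big)^2\le C\deg(f^n|W)\,\area h^{-1}(W\setminus W').
$$
\end{lemma}

\begin{proof}
Since $h$ is uniformly continuous, there is a function $u_0$ on $\Chat$, with Lipschitz constant independent of $y$, which is $1$ on $h^{-1}(\overline{B(y,r)})$ and $0$ outside $h^{-1}(B(y,2r))$. Put $u=u_0\circ g^n$ on $h^{-1}(W)$ and $u=0$ elsewhere. Then $\iint|\nabla u|^2\le C\deg(f^n|W)$, and $\nabla u=0$ almost everywhere outside $h^{-1}(W\setminus W')$.

The set $W$ misses a hemisphere, whose preimage under $h$ is a continuum of diameter at least $c$. For $0<t<1$, the level set $\{u=t\}$ separates this continuum from $h^{-1}(W')$, so it has length at least $c\diam h^{-1}(W')$. The lemma follows from the coarea formula and the Cauchy--Schwarz inequality.
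\end{proof}

Call $x\in J$ \emph{conical} if there is $r>0$ such that, along a sequence $n\to\infty$, the degree of $f^n$ on the pull-back of $B(f^n(x),2r)$ containing $x$ is bounded. These pull-backs $W$ shrink to $x$, so $\area h^{-1}(W\setminus\{x\})\to0$. By Lemma~\ref{area}, the fiber of $h$ over a conical point is a single point. A point of $J$ whose orbit eventually stays away from $C_f$ is conical. In particular, periodic points in $J$ are conical.

For the other points we build a puzzle and use the following theorem, which rests on the work of Kozlovski and van Strien \cite{KvS}. It is the case of \cite[Theorem C]{DS} in which the domain has finitely many components and is compactly contained in the range.

\begin{known}[\cite{KvS,DS}]\label{box}
Let $\mathcal U\Subset\mathcal V\subset\mathbb C$ each be a finite union of Jordan domains with disjoint closures. Let $G:\mathcal U\to\mathcal V$ be holomorphic and map each component properly onto a component. Then every component of the set of non-escaping points is a single point, or is mapped by an iterate of $G$ into a periodic component which is not a point.
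\end{known}

\begin{lemma}\label{puzzle}
For every $\epsilon>0$ there is an open set $O\subset\Omega$, containing $C_f\cap J$, such that $f^{-1}(O)\subset O$ and the components of $O$ are simply connected and have diameter at most $\epsilon$.
\end{lemma}

\begin{proof}
We may assume that $\epsilon$ is small. By Lemma~\ref{shrink} we can choose $m$ such that $\omega_m\le\epsilon$ and every path in $\Omega$ with $4dm$ $\delta$-pieces lifts under $f^m$ to paths of diameter less than $\delta$. Take disks $B_c$ about the points $c\in C_f\cap J$, so small that for $0\le i\le2m$ the set $f^i(B_c)$ lies in $\Omega$ and has diameter at most $\delta$. Put $B=\bigcup B_c$ and $O_n=\bigcup_{0\le i<n}f^{-i}(B)$. Then
$$
f^m(O_{n+m})\subset O_n\cup\bigcup_{i=1}^mf^i(B)\subset\Omega .
$$

We show by induction on $n=0,m,2m,\dots$ that $\diam f^m(K)\le\delta$ for every component $K$ of $O_n$. The set $O_0$ is empty. Let $K$ be a component of $O_{n+m}$. Two points of $f^m(K)$ are joined by a chain of overlapping domains, each of which is a component of $O_n$ or one of the at most $(2d-2)m$ sets $f^i(B_c)$. Distinct components of $O_n$ are disjoint, so a shortest chain has at most $4dm$ members. Hence the two points are joined by a path whose image under $f^m$ lies in $\Omega$ and has $4dm$ $\delta$-pieces. Their distance is therefore less than $\delta$, which completes the induction.

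It follows that the components of $O'=\bigcup_nO_n$ have diameter at most $\omega_m$. Let $O$ be the union of the small disks bounded by Jordan curves in $O'$. Filling a component of $O'$ in this way gives a simply connected domain of the same diameter, and two such domains are nested or disjoint. So the components of $O$ have the required form. A small disk contains at most one critical value, so its pull-backs of order one are small disks. Since $f^{-1}(O')\subset O'$, we get $f^{-1}(O)\subset O$.
\end{proof}

\begin{proposition}\label{inj}
The map $h$ is a homeomorphism.
\end{proposition}

\begin{proof}
If $f^n(x)\in U$, then $g^n$ maps the connected set $h^{-1}(x)$ to a point, so $h^{-1}(x)$ is a point. Let $x\in J$.

Take $O$ from Lemma~\ref{puzzle}, and call the components of $f^{-n}(O)$ \emph{puzzle pieces of depth $n$}. Write $Y_n(z)$ for the one containing $z$. Puzzle pieces are nested or disjoint, and their diameters tend to zero with the depth. If $\epsilon$ is small, each contains at most one critical value, so all of them are simply connected. Choose $\varrho$ such that $O$ contains the $2\varrho$-neighborhood of $C_f\cap J$, and let $Z$ be its $\varrho$-neighborhood. If the orbit of $x$ enters $Z$ only finitely often, then $x$ is conical. So assume that it does so infinitely often. Then every point of the orbit lies in puzzle pieces of all depths.

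\emph{Case 1: the gaps between visits to $Z$ are unbounded.} Choose $l$ such that a puzzle piece of depth at least $l$ which meets $J\setminus Z$ contains no critical point. If $z$ is on the orbit of $x$ and $z,f(z),\dots,f^{n-1}(z)\notin Z$, then
\begin{equation}\label{degl}
\deg(f^n|Y_n(z))\le d^l.
\end{equation}
Given $n$, choose such a point $z$, and let $s\ge0$ be the first time with $f^s(x)\in Y_n(z)$. The puzzle pieces $Y_{n+s-i}(f^i(x))$, $0\le i<s$, are pairwise disjoint, since an inclusion between two of them would give an earlier entry. So each critical point lies in at most one of them, and $f^{n+s}$ has degree at most $d^{2d-2+l}$ on $Y_{n+s}(x)$.

Let $t\ge n+s$ be the first time with $f^t(x)\in Z$. By (\ref{degl}) again, $f^t$ has degree at most $d^{2d-2+2l}$ on $Y_t(x)$, and its image contains $B(f^t(x),\varrho)$. Hence $x$ is conical.

\emph{Case 2: the gaps are bounded.} Then the closure $X$ of the orbit of $x$ is a compact forward invariant subset of $O$. It meets finitely many puzzle pieces of each depth. For large $l$, those of depth $l$ are compactly contained in those of depth $0$. Taking preimages under $h$, we obtain finite unions of simply connected domains $\mathcal U_0\Subset\mathcal V_0$ such that $g^l$ maps each component of $\mathcal U_0$ properly onto a component of $\mathcal V_0$.

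Replace each component of $\mathcal V_0$ by a compactly contained smooth Jordan domain, so large that the union $\mathcal V$ contains $\overline{\mathcal U_0}$ and the critical values of $g^l|\mathcal U_0$. Put $\mathcal U=\mathcal U_0\cap g^{-l}(\mathcal V)$. Theorem~\ref{box} applies to $g^l:\mathcal U\to\mathcal V$, and $h^{-1}(x)$ lies in a component of its non-escaping set.

The image of any such component under $h$ lies in puzzle pieces of arbitrarily large depth, so it is a single point of $J$. A periodic component therefore lies in the fiber over a periodic point, and is a point. By Theorem~\ref{box}, all components are points, and so is $h^{-1}(x)$.
\end{proof}

\section{Upper bound for $\lambda$ of a rational map}

In this section $f$ is a rational map satisfying the hypotheses of Theorem~\ref{main}, and we prove that $\lambda(f)<1$. We use three ideas from elsewhere: mean porosity \cite{PR}, the gain of length on wiggly sets \cite{BJ,GJM}, and the exchange of patterns as in \cite{Ke}.

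Fix a small $\delta$, and let $\tau$ be as in Lemma~\ref{shrink}. For $y\in\Omega$ and $x\in f^{-k}(y)$, let $V(x)\subset V^+(x)$ be the pull-backs of order $k$ of $\overline{B(y,\delta)}$ and $B(y,2\delta)$ containing $x$. Put $s(x)=\diam V(x)$.

No critical point in $\Omega$ is periodic. So for every $\eta>0$ there is a neighborhood $Z_\eta$ of $C_f$ which an orbit segment of length $k$ in $\Omega$ visits at most $\eta k+C$ times. Since pull-backs shrink uniformly, the degree of $f^k$ on $V^+(x)$ is therefore $e^{o(k)}$, uniformly in $x$ and $y$. The proof of Lemma~\ref{area} applies with $g=f$ and $h=\mathrm{id}$, and gives
\begin{equation}\label{la}
\sum_{x\in X}s(x)^2\le e^{o(k)}\area\bigcup_{x\in X}V^+(x)\qquad\text{for all }X\subset f^{-k}(y).
\end{equation}

Given $r_0,\kappa>0$, call $n\in[1,k]$ a \emph{good time} for $x$ if $f^n$ maps a neighborhood of $x$ univalently onto $B(f^n(x),r_0)$. Call $x\in f^{-k}(y)$ \emph{typical} if it has at least $\kappa k$ good times.

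\begin{lemma}\label{typical}
If $r_0$ and $\kappa$ are small, then for large $k$ and all $y\in\Omega$, at most $e^{\tau k/2}$ points of $f^{-k}(y)$ are not typical.
\end{lemma}

\begin{proof}
We encode the orbit $x_n=f^n(x)$ backwards from $x_k=y$. At a good time $n$, record which preimage of $x_n$ is $x_{n-1}$, and go to $n-1$.

At any other time $n\ge1$, let $i<n$ be the largest index such that no branch of $f^{-(n-i)}$ on $B(x_n,r_0)$ sends $x_n$ to $x_i$. The pull-back of this disk containing $x_i$ then contains a critical point $c$. The univalent pull-back containing $x_{i+1}$ is the one containing $f(c)$. So $x_n$, $i$ and $c$ determine $x_{i+1}$. Record $c$ and the choice of $x_i$, and jump to $i$.

Fix $\eta>0$. If $r_0$ is small, each jump has length at least $1/\eta$ or ends in $Z_\eta$. So there are at most $2\eta k+C$ jumps. A point which is not typical is thus determined by a subset of $\{0,\dots,k\}$ with at most $(\kappa+2\eta)k+C$ elements, each carrying one of at most $2d^2$ labels. For small $\kappa$ and $\eta$, there are at most $e^{\tau k/2}$ such codes.
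\end{proof}

Fix such $r_0$ and $\kappa$. We use the dyadic squares obtained by projecting the faces of a cube to the sphere. Derivatives $|Df|$ are spherical.

\begin{lemma}\label{squares}
There is $c_1>0$ with the following property. Fix integers $N,q\ge1$. Given $k$, call a dyadic square $Q$ \emph{regular} if, for some $n\le k-N$, the map $f^n$ is univalent on $Q$ with distortion at most $2$ and $f^n(Q)$ contains a disk of radius $c_1$. Suppose that some squares are marked, and that every regular square contains a marked square exactly $q$ generations finer. Then
$$
\sum s(x)^2\le Ce^{-ck},
$$
where the sum is over the typical $x\in f^{-k}(y)$ such that every point of $V^+(x)$ lies in fewer than $ck$ marked squares. The constants $C,c>0$ do not depend on $k$, $y$ or the marking.
\end{lemma}

\begin{proof}
Let $x$ be typical and $x'\in V^+(x)$. For all but boundedly many good times $n$ we have $n\le k-N$ and $\diam f^n(V^+(x))<r_0/2$. By Koebe's theorem, each such $n$ yields a regular square containing $x'$ with side comparable to $|Df^n(x')|^{-1}$, for a constant $c_1$ depending only on $r_0$. If $n<n'$ are two such times, then $|Df^{n'}(x')|/|Df^n(x')|\ge cr_0/\omega_{n'-n-1}$. So each square arises boundedly often, and for large $k$ the point $x'$ lies in at least $c'k$ regular squares, with $c'>0$ fixed.

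Fix a residue class of generations modulo $q$, and follow a random point of the cube through the squares of these generations. Whenever the current square is regular, the next is marked with conditional probability at least $4^{-q}$. By the Azuma--Hoeffding inequality, the probability of meeting $c'k/q$ regular squares but fewer than $4^{-q}c'k/2q$ marked ones is exponentially small in $k$. Summing over the residue classes and applying (\ref{la}) completes the proof.
\end{proof}

Let $M=2^u\ge2$. A path of small diameter $\varrho$ is \emph{$M$-straight} if it does not contain $M+1$ non-overlapping subpaths of diameter $\varrho/M$. If $a$ and $b$ are points of such a path at distance $\varrho$, cutting greedily shows that
$$
\dist(a,z)+\dist(z,b)\le(1+4/M)\varrho
$$
for every point $z$ of it. So as $M\to\infty$, an $M$-straight path is within Hausdorff distance $o(\varrho)$ of a geodesic segment. A \emph{scale} is a number $\delta2^{-i}$, $i\ge0$. A scale is \emph{bent} at a parameter $t$ of a path if no $M$-straight subpath containing $t$ has that diameter.

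\begin{lemma}\label{weights}
Put $\theta=(1+1/M)^{-1/u}$. Let a path of diameter at least $\delta$ be cut at parameters $t_0<\dots<t_n$, including its ends. Let $s_i>0$ be at least the diameter of each piece adjacent to $t_i$, and let $b_i$ be the number of scales larger than $s_i$ which are bent at $t_i$. Then $\sum_is_i\theta^{b_i}\ge c\delta$, where $c$ depends only on $M$.
\end{lemma}

\begin{proof}
We may assume that all $s_i<\delta$. We build a tree of subpaths whose root has diameter $\delta$ and mass $\delta$. An $M$-straight node of diameter $\varrho$ gets two non-overlapping children of diameter $\varrho/2$. Any other node gets $M+1$ non-overlapping children of diameter $\varrho/M$. Mass is divided equally among the children.

A node of diameter $\varrho$ with $e$ non-straight proper ancestors has mass $\varrho\theta^{ue}$. If it contains $t$, then at most $ue$ scales larger than $\varrho$ are bent at $t$. So a node which contains $t_i$ and has diameter $\varrho\le Ms_i$ has mass at most $\varrho\theta^{b_i-u}$. At most two nodes of each diameter contain $t_i$, so these nodes have total mass at most $Cs_i\theta^{b_i}$.

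Every infinite branch of the tree passes through a node of this kind. Indeed, all nodes of the branch meet some piece $[t_i,t_{i+1}]$, and the last one of diameter larger than $\min(s_i,s_{i+1})$ must contain $t_i$ or $t_{i+1}$. Hence the total mass of these nodes is at least $\delta$.
\end{proof}

For the next two lemmas assume $U=\emptyset$. Expansion then implies that the Julia set is the whole sphere. Choose a repelling periodic point $p$, of period $\nu$, which is not on a critical orbit. Let $\Lambda:\mathbb C\to S^2$ be its Poincar\'e function:
$$
\Lambda(0)=p,\qquad\Lambda'(0)\ne0,\qquad f^\nu(\Lambda(\mu z))=\Lambda(z),\qquad|\mu|<1.
$$
Let $\mathcal G$ be the set of holomorphic germs $T$ at $0$ such that $f^{\nu n}\circ\Lambda\circ T=\Lambda$ for some $n\ge0$. These germs are univalent, and $\mathcal G$ is closed under composition whenever it is defined. Every $\zeta$ with $f^{\nu n}(\Lambda(\zeta))=p$ occurs as $T(0)$, so these values are dense in $\mathbb C$. Write $\mathcal NT=T''/T'$, so that
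$$
\mathcal N(T\circ S)=(\mathcal NT\circ S)\,S'+\mathcal NS.
$$

\begin{lemma}\label{germs}
There are $T_1,\dots,T_l\in\mathcal G$ such that the points $\mathcal NT_i(0)$ are distinct and do not lie on a union of two real lines.
\end{lemma}

\begin{proof}
We first find $T\in\mathcal G$ with $\mathcal NT(0)\ne0$, using Ritt's theorem as in \cite{ES}. If there is none, the chain rule and the density show that all germs in $\mathcal G$ are affine. The set $\Lambda^{-1}(p)$ is infinite, so $\Lambda$ is invariant under an infinite group of affine maps. This group contains a non-trivial translation, since otherwise it would be abelian, fix a point, and be finite. Thus $\Lambda$ is periodic. By Ritt's theorem \cite{Ri}, a rational map with a periodic Poincar\'e function is a power, Chebyshev or Latt\`es map. These are critically finite with a parabolic orbifold, contrary to our hypothesis.

Suppose that all the values $\mathcal NS(0)$, $S\in\mathcal G$, lie on two lines. For each $S$, the points
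$$
\mathcal N(T\circ\mu^nS)(0)=\mathcal NS(0)+\mu^nS'(0)\,\mathcal NT(\mu^nS(0))
$$
converge to $\mathcal NS(0)$ and differ from it for large $n$. So the argument of $\mu^nS'(0)\mathcal NT(0)$ modulo $\pi$ approaches the set of the two directions. Hence $\arg(S_1'(0)/S_2'(0))$ takes at most three values modulo $\pi$ for $S_1,S_2\in\mathcal G$. For $S_1=T\circ S_2$ this ratio is $T'(S_2(0))$. That is impossible, because $T'$ is not constant and the points $S_2(0)$ are dense near $0$. Finally, the space of pairs of projective lines is compact, so finitely many germs suffice.
\end{proof}

We now choose a small disk $B=B(p,3\varrho)$ and then a large multiple $m$ of $\nu$, and put $G=f^m$. By a \emph{branch} we mean an inverse branch of some $G^n$, $n\ge0$, defined on $B$. We can arrange the following.

\begin{itemize}
\item[(i)] There is $j_0$ such that, for all $j\ge j_0$, every disk of radius $c_1$ contains the image of $B$ under an inverse branch of $f^j$. For $\nu$ consecutive values of $j$ this follows from (\ref{dense}) when $\varrho$ is small. For the others, compose with the inverse branch of $f^\nu$ fixing $p$.
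\item[(ii)] For suitable $n_i$, the maps $\psi_i=\Lambda\circ\mu^{n_i}T_i\circ\Lambda^{-1}$ are distinct inverse branches of $G$ mapping $B$ into $B(p,\varrho)$.
\item[(iii)] $6\varrho\le\delta_0$, $\omega_m<\varrho$, and every branch other than the identity has derivative at most $1/4$ on $B(p,2\varrho)$.
\end{itemize}

Following the construction of nice sets in \cite{RL}, let $\Delta$ be the component of $\bigcup_{n\ge0}G^{-n}(B(p,\varrho))$ containing $p$. By induction on the number of terms in this union, using (iii), each of its components lies in $B(p,2\varrho)$ or has diameter at most $\omega_m$. So $\Delta\subset B(p,2\varrho)$, and every branch $\chi$ satisfies
\begin{equation}\label{nice}
\chi(\Delta)\cap\Delta\ne\emptyset\ \Longrightarrow\ \chi(\Delta)\subset\Delta\ \text{ and }\ \chi(B)\subset B.
\end{equation}
By Koebe's theorem, fix $c_2>0$ so small that for all $z\in\Delta$ and all branches $\Phi$, the disk of radius $2c_2|D\Phi(z)|$ about $\Phi(z)$ lies in $\Phi(B(z,\varrho/2))$.

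\begin{lemma}\label{bend}
If $\varrho$ is small and $m$ is large, there is $M=2^u$ with the following property. For every path $\beta$ and every parameter $t$ with $z=\beta(t)\in\Delta$, there is an index $i$ such that, for all branches $\Psi$, no subpath of $\beta$ in $B$ containing $t$ is mapped by $\Psi\psi_i$ to an $M$-straight path with diameter between $c_2|D(\Psi\psi_i)(z)|$ and $2c_2|D(\Psi\psi_i)(z)|$.
\end{lemma}

\begin{proof}
Use $\Lambda^{-1}$ as a coordinate on $B$, and write the pull-back of the spherical metric by $\Psi\psi_i$ as $e^v|dz|$. By the chain rule and Koebe's theorem, $2\partial v=\mathcal NT_i+O(|\mu|^{n_i})$, uniformly in $\Psi$. So if $\varrho$ is small and then $m$ is large, $2\partial v$ is as close to $\mathcal NT_i(0)$ as we wish. We arrange that no $l$ points this close to $\mathcal NT_1(0),\dots,\mathcal NT_l(0)$ lie on two lines.

Suppose the lemma fails for every $M$. Then for each $M$ there are $\beta$ and $t$, and for each $i$ there are a branch $\Psi_i$ and a subpath $\beta_i$ with an $M$-straight image of the stated size. Normalize the corresponding metrics to have density one at $\beta(t)$, and let $M\to\infty$ along a subsequence. Then $\beta(t)$ converges to a point $z$, the metrics converge smoothly to metrics $e^{v_i}|dz|$, and the trace of $\beta_i$ converges to a non-degenerate geodesic arc of $e^{v_i}|dz|$ containing $z$.

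For each $i$, the part of $\beta_i$ before $t$ or the part after $t$ has a non-degenerate limit. Parts on the same side of $t$ are nested. So the indices fall into at most two groups, and the geodesics of one group have a common subarc containing $z$. If this subarc has unit tangent $e$ and Euclidean curvature $\varkappa$ at $z$, the geodesic equation reads
$$
\varkappa+\operatorname{Im}\big(2\partial v_i(z)\,e\big)=0.
$$
Thus the points $2\partial v_i(z)$ lie on two lines, a contradiction.
\end{proof}

We return to a general trap $U$. Let $\gamma\subset\Omega\setminus P_k$ be a Jordan curve, $y\in\gamma$ and $x\in f^{-k}(y)$. If $U\ne\emptyset$, put $w(x)=s(x)$. If $U=\emptyset$, take $M$ from Lemma~\ref{bend} and $\theta$ from Lemma~\ref{weights}, and put
$$
w(x)=s(x)\,\theta^{b(x)}.
$$
Here $b(x)$ is the number of scales larger than $s(x)$ which are bent at $x$ for the component of $f^{-k}(\gamma)$ through $x$, parametrized periodically.

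\begin{lemma}\label{sum}
There are $C,c>0$, independent of $k$, $\gamma$ and $y$, such that the sum of $w(x)^2$ over the typical points $x\in f^{-k}(y)$ is at most $Ce^{-ck}$.
\end{lemma}

\begin{proof}
Suppose $U\ne\emptyset$. By (\ref{dense}), the complement of $J$ is dense. So there is $N$ such that every disk of radius $c_1$ contains a disk of definite radius which $f^{N-1}$ maps into $U$. Mark a square $Q$ if $f^{k-1}(Q)\subset U$. The hypothesis of Lemma~\ref{squares} holds for a suitable $q$, and no point of any $V^+(x)$ lies in a marked square. This proves the lemma in this case.

Suppose $U=\emptyset$. Fix $N_0$ with $\omega_{N_0-1}<\varrho/2$. Call $n\ge1$ a \emph{visit} of $x$, with \emph{label} $i$, if $mn\le k-N_0$ and $x\in\Psi\psi_i(\Delta)$ for some inverse branch $\Psi$ of $G^{n-1}$ on $B$.

\emph{Points with few visits.} Mark a square if it lies in a set $\Psi\psi_1(B(p,\varrho/2))$, with $\Psi$ and $n$ as above, and its side is at least $c_3$ times the diameter of that set. By (i), applied with $j_0\le j<j_0+m$ in the appropriate residue class modulo $m$, the hypothesis of Lemma~\ref{squares} holds for suitable $N$, $q$ and $c_3$. If such a set meets $V^+(x)$, then $G^n(V^+(x))\subset B(p,\varrho)$, so $n$ is a visit of $x$. Each visit accounts for boundedly many marked squares about a given point. Hence, for some $c_4>0$, the typical points with fewer than $c_4k$ visits contribute at most $Ce^{-ck}$.

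\emph{Changing labels.} Let $n$ be a visit of $x=\Psi\psi_i(z)$, and put $x'=\Psi\psi_{i'}(z)$. Then $x'\in f^{-k}(y)$. We claim that $x'$ has the same visits as $x$, with the same labels except at $n$. Let $n'$ be another visit of $x$, say $x=\Psi'\psi_j(z')$.

If $n'>n$, the branch $\chi=G^n\circ\Psi'$ sends $\psi_j(z')\in\Delta$ to $z\in\Delta$. By (\ref{nice}), $\Psi\psi_{i'}\chi$ is a branch, and $x'=\Psi\psi_{i'}\chi\psi_j(z')$.

If $n'<n$, the branch $\chi=G^{n'}\circ\Psi$ sends $\psi_i(z)\in\Delta$ to $z'\in\Delta$. By (\ref{nice}), $\Psi=\Psi'\psi_j\chi$ and $\chi\psi_{i'}(z)\in\Delta$, so $x'\in\Psi'\psi_j(\Delta)$. The claim follows by symmetry.

Thus $f^{-k}(y)$ splits into classes. The points of a class have the same visits $n_1<\dots<n_e$, and they are
$$
x=\Phi_x(z),\qquad\Phi_x=\chi_0\psi_{i_1}\chi_1\psi_{i_2}\cdots\chi_{e-1}\psi_{i_e},
$$
where $z\in\Delta$ and the branches $\chi_a$ are fixed, and the labels $i_1,\dots,i_e$ are arbitrary. Moreover $V(x)=\Phi_x(V')$ for a fixed set $V'\subset B(p,5\varrho/2)$. By Koebe's theorem, $s(x)$ is comparable to $|D\Phi_x(z)|\diam V'$, and it changes by a bounded factor when one label is changed. Give the class the probability distribution proportional to $s(x)^2$. Then, conditionally on all other labels, each label takes each value with probability at least a constant $c_5>0$.

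\emph{Points with many visits.} Reveal the labels in the order $i_e,\dots,i_1$. The labels after $i_a$ determine the point $G^{n_a}(x)$, and hence the component of $f^{-(k-mn_a)}(\gamma)$ through it. With conditional probability at least $c_5$, the label $i_a$ is the index which Lemma~\ref{bend} assigns to this curve and this point. In that case, by the choice of $c_2$, any scale between $c_2|DG^{n_a}(x)|^{-1}$ and twice this number is bent at $x$.

By (iii) these ranges are disjoint for different $a$, and all but boundedly many of them lie in $(s(x),\delta]$. Therefore, summing over the class,
$$
\sum w(x)^2\le C\big(1-c_5(1-\theta^2)\big)^e\sum s(x)^2 .
$$
Summing over the classes with $e\ge c_4k$ and using (\ref{la}) completes the proof.
\end{proof}

\begin{proposition}\label{nec}
If $f$ is a rational map satisfying the hypotheses of Theorem~\ref{main}, then $\lambda(f)<1$.
\end{proposition}

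\begin{proof}
Let $k$ be large, so that in particular $\omega_k<\delta/2$. Let $\gamma\subset\Omega\setminus P_k$ be a Jordan curve and $L=|\gamma|_\delta$. If $L=0$, all preimages of $\gamma$ have coarse length zero. Otherwise cut $\gamma$ at no more than $2L$ points into $\delta$-pieces. Let $\gamma'$ be a component of $f^{-k}(\gamma)$, of degree $e$. It contains at most $2eL$ preimages of the cut points. Let $X(\gamma')$ be the set of the typical ones, and let $a(\gamma')$ be the number of the others.

Take $|\gamma'|_\delta$ non-overlapping subarcs of $\gamma'$ of diameter at least $\delta$, and enlarge each to a union of lifted pieces. Each cut point of $\gamma'$ is used at most twice. If an enlarged subarc contains only typical cut points, then the sum of $w$ over them is at least $c\delta$. This is the triangle inequality if $U\ne\emptyset$, and Lemma~\ref{weights} if $U=\emptyset$. Hence
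$$
|\gamma'|_\delta\le\min\big\{|\gamma'|_\delta,\,2a(\gamma')\big\}+C\sum_{x\in X(\gamma')}w(x).
$$
By Lemma~\ref{shrink}, $|\gamma'|_\delta/\deg\gamma'\le CL\exp(-\tau k)$. With the Cauchy--Schwarz inequality, this gives
$$
\frac{|\gamma'|_\delta^2}{\deg\gamma'}\le CL\exp(-\tau k)\,a(\gamma')+CL\sum_{x\in X(\gamma')}w(x)^2 .
$$
Sum over $\gamma'$, and apply Lemmas~\ref{typical} and~\ref{sum} at each cut point of $\gamma$. We obtain
$$
\Theta_k(\delta,\delta)\le C\exp(-\tau k/2)+C\exp(-ck),
$$
so $\lambda(f)<1$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Suppose $\lambda(f)<1$. Proposition~\ref{semi} gives a rational map $g$ and a map $h$ with $h\circ g=f\circ h$ which is conformal over $U$. By Proposition~\ref{inj}, $h$ is a homeomorphism. This proves (a).

Suppose that a homeomorphism $H$ conjugates $f$ to a rational map $g$. Then $H(U)$ is a trap for $g$, since an attractive cycle of a rational map which is not super-attractive attracts an infinite critical orbit. The map $g$ is expanding with this trap, and it is not critically finite with a parabolic orbifold. By Lemma~\ref{limit} and Proposition~\ref{nec}, $\lambda(f)=\lambda(g)<1$. This proves (b).

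The last assertion follows from the formula $\lambda(f)=\inf_n\Theta_n(\delta,\delta)^{1/n}$ of Lemma~\ref{limit}. \qed

\end{document}
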